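\documentclass[10pt]{article}

\usepackage[english]{babel}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=2cm,right=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{df}[theorem]{Definition}
\newtheorem{as}[theorem]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\id}{\mathrm{id}}

\title{Rigidity of Kolmogorov skew products with hyperbolic base and horocycle flow in the fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We consider skew products over a hyperbolic diffeomorphism whose fiber is the product of a horocycle flow, driven by $1+\varphi$, and an arbitrary ergodic flow, driven by the zero mean cocycle $\varphi$. They are Kolmogorov and have the entropy of the base. We prove that every measurable factor map between two such systems is given on the fiber, up to a motion along orbits, by a covering of hyperbolic surfaces and a factor map of flows. In particular the isomorphism class of the skew product determines the surface, the flow and the variance of $\varphi$. This embeds all ergodic flows, together with their factor maps, into Kolmogorov automorphisms of one fixed entropy, by a formula which preserves smoothness and analyticity. We deduce that there are real-analytic Kolmogorov diffeomorphisms with no measurable square root, and smooth ones which are weakly isomorphic but not isomorphic.
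\end{abstract}

\tableofcontents

\section{Introduction}
A Bernoulli system is determined up to isomorphism by its entropy \cite{Or70}, so it keeps no other trace of the way it was constructed. Kolmogorov automorphisms are far more varied. There are uncountably many of the same entropy \cite{OS}, there are examples with no square root \cite{Or73} and non-isomorphic examples with isomorphic squares \cite{Ru76}, and Hoffman \cite{Ho} developed a general method for producing such phenomena. These constructions proceed by cutting and stacking, with combinatorics designed to control isomorphisms. In smooth dynamics the main source of Kolmogorov systems which may fail to be Bernoulli is the class of skew products
$$(x,z)\mapsto(S(x),K_{\varphi(x)}(z)),$$
with $S$ hyperbolic and $K_t$ a flow. The basic question about them is how much of the flow can be read off from the isomorphism class of the skew product.

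Sometimes nothing can. Rudolph \cite{Ru78} proved that weakly mixing isometric extensions of Bernoulli systems are Bernoulli. For aperiodic cocycles of zero mean, Dong and Kanigowski \cite{DK} obtained Bernoullicity with a typical translation flow in the fiber, and Nowak \cite{No} obtained it for Kochergin flows with exponent below $1/2$ and almost every rotation. See also \cite{Do} for cocycles with values in $PSL_2(\R)$.

In the other direction, non-Bernoulli skew products were found by Katok \cite{Kat}, Kalikow \cite{Kal}, Rudolph \cite{Ru88}, and Kanigowski, Rodriguez Hertz and Vinhage \cite{KRV}. The last paper treats strongly degenerate Kochergin flows with a cocycle of nonzero mean, and it names horocycle flows as a case to be studied next. Austin \cite{Au} showed that the entropy of the fiber is an invariant of random walks in random scenery. Gerber and Kunde \cite{GK} applied Katok's construction to specially built fibers to show that isomorphism of Kolmogorov diffeomorphisms is not a Borel relation. As far as we know, no earlier result recovers a general fiber flow up to isomorphism, or describes what a measurable map between two such systems does on the fiber.

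Here we do both, for every ergodic flow, after placing a drifting horocycle flow next to it. Let $G=PSL_2(\R)$ and $u_t=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$. We use the following data.
\begin{itemize}
\item A mixing Anosov diffeomorphism $(X,S,\lambda)$, where $\lambda$ is the Gibbs measure of a H\"older potential.
\item An aperiodic H\"older cocycle $\varphi:X\to\R$ with $\int\varphi\,d\lambda=0$ (see Section 2.2).
\item A torsion-free cocompact lattice $\Gamma<G$, and $Y=\Gamma\backslash G$ with its Haar probability measure $m$.
\item An ergodic flow $(M,K_t,\nu)$ on a standard probability space. It may have any entropy, and $M$ may be a point.
\end{itemize}
On $(X\times Y\times M,\lambda\times m\times\nu)$ define
\begin{equation}\label{defT}
T(x,y,z)=\big(S(x),\ yu_{1+\varphi(x)},\ K_{\varphi(x)}(z)\big).
\end{equation}
By a \emph{covering} $\pi:\Gamma\backslash G\to\Gamma'\backslash G$ we mean a map commuting with the right action of $G$. Equivalently, $\pi$ is the derivative of an orientation preserving Riemannian covering of the hyperbolic surfaces $\Gamma\backslash\mathbb H\to\Gamma'\backslash\mathbb H$.

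\begin{theorem}\label{main}
The automorphism $T$ is Kolmogorov and $h(T)=h_\lambda(S)$. Let $T'$ be given by \eqref{defT} for a second set of data, marked with primes, and let $\Phi$ be any measurable factor map from $T$ to $T'$. Denote by $\xi$ its $X'$ coordinate. Then there are a covering $\pi:Y\to Y'$, a factor map $\Psi$ from $K_t$ to $K'_t$ and a measurable real function $\tau$ such that for a.e. $p=(x,y,z)$
$$\Phi(p)=\big(\xi(p),\ \pi(y)u_{\tau(p)},\ K'_{\tau(p)}(\Psi(z))\big),\qquad \varphi'(\xi(p))=\varphi(x)+\tau(Tp)-\tau(p).$$
The triple $(\pi,\Psi,\tau)$ is unique, and the assignment $\Phi\mapsto(\pi,\Psi)$ respects composition.
\end{theorem}

This is an analogue, for Kolmogorov automorphisms, of Ratner's rigidity theorem for horocycle flows \cite{Ra82}. One cannot ask for a similar description of $\xi$, since the base may have a Bernoulli direct factor on which $\varphi$ does not depend. Write $\rho^2(\varphi)$ for the variance in the central limit theorem for $\varphi$, and $C(\cdot)$ for the measurable centralizer.

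\begin{cor}\label{corclass}
\begin{enumerate}
\item If $T'$ is a factor of $T$, then $\rho^2(\varphi)=\rho^2(\varphi')$.
\item Suppose that $T$ and $T'$ have the same base and cocycle. Then $T'$ is a factor of $T$ if and only if $Y$ covers $Y'$ and $K'_t$ is a factor of $K_t$. They are isomorphic if and only if $\Gamma$ and $\Gamma'$ are conjugate in $G$ and the two flows are isomorphic.
\item There is a split surjective homomorphism $C(T)\to\mathrm{Isom}^+(\Gamma\backslash\mathbb H)\times C(K_t)$.
\end{enumerate}
\end{cor}

Thus, with the other data fixed, $K_t\mapsto T$ is a functor from all ergodic flows to Kolmogorov automorphisms of a fixed entropy, and it has a left inverse. For the Kochergin flows of \cite{No}, the $(x,z)$ factor of $T$ is Bernoulli and does not depend on the flow at all, while $T$ determines the flow completely. We do not settle whether entropy, variance, surface and flow form a complete set of invariants when the base and cocycle also vary.

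Formula \eqref{defT} preserves smoothness and analyticity, so it brings the classical counterexamples into the smooth category.

\begin{cor}\label{coran}
On a closed five-dimensional manifold there are real-analytic volume preserving Kolmogorov diffeomorphisms $T_0$ and $T_1$ such that
\begin{enumerate}
\item $T_1$ has no measurable square root, and hence does not embed in a measure preserving flow;
\item $T_0^2=T_1^2$, but $T_0$ and $T_1$ are not isomorphic;
\item neither $T_0$ nor $T_1$ is isomorphic to its inverse.
\end{enumerate}
\end{cor}

\begin{cor}\label{corweak}
There are two $C^\infty$ volume preserving Kolmogorov diffeomorphisms of closed eight-dimensional manifolds, each of which is a factor of the other, but which are not isomorphic.
\end{cor}

A Markov partition \cite{Bo} identifies $(X,S,\lambda)$ with a mixing subshift of finite type carrying a Gibbs measure, and $\varphi$ remains H\"older. Theorem \ref{main} is therefore a consequence of its symbolic version.

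\begin{theorem}\label{mainsft}
The conclusions of Theorem \ref{main} hold when the bases of $T$ and $T'$ are mixing subshifts of finite type with Gibbs measures of H\"older potentials.
\end{theorem}

\paragraph{Outline of the proof}
The $Y'$ coordinate of $\Phi$ maps every orbit of $T$ into a horocycle, and in $n$ steps it advances by $n+O(n^{2/3})$. We call such a map a clock. The main task is to find all clocks of $T$.

In Section 4 we show that two clocks which are close more than half of the time lie on the same horocycle. This turns approximate information into exact information. The statement is a version of the basic lemma in Ratner's work on time changes \cite{Ra86}, and we prove it by sorting times according to the dyadic size of the transversal distance, as in \cite{KRV}. We then use Ratner's renormalization by the geodesic flow to show that every clock of a horocycle flow is algebraic. Related results on time changes of unipotent flows appear in \cite{AFR,LW}. The maps we meet need not be invertible, measure preserving or monotone along orbits, so we give a complete proof.

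In Section 5 we apply the basic lemma to pairs of points on a common stable or unstable set. As in Hopf's argument, this shows that the horocycle indicated by a clock does not depend on $x$. Next we use the fact that $\varphi$ has zero mean: typical trajectories issued from $(y,z)$ and $(yu_s,z)$ can be made to meet after $O(|s|)$ steps. So for fixed $z$ we obtain a clock of the horocycle flow, and with it the covering $\pi$. Now $\varphi$ is determined up to a coboundary, and we recover $K_t$ as the Mackey range of this cocycle (compare \cite{LL}). The required facts about $\varphi$ are collected in Section 3.

\section{Basic definitions and facts}

\subsection{Measure theory}
Probability spaces are standard, flows are jointly Borel measure preserving actions of $\R$, and maps that agree almost everywhere are identified. A factor map of flows is a measure preserving $\Psi$ with $\Psi\circ K_t=K'_t\circ\Psi$ a.e. for every $t$. After a change on a null set, this identity holds for all $t$ on an invariant set of full measure \cite[Appendix B]{Zi}. We always use such a version.

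An endomorphism $R$ of a $\sigma$-finite measure space is \emph{exact} if every bounded function which has the form $f_n\circ R^n$ for each $n\ge1$ is constant a.e. The natural extension of an exact endomorphism of a probability space is Kolmogorov. If $V_t$ is a flow and $\psi$ is a measurable map into a compact metric space, then $\psi\circ V_t\to\psi$ in measure as $t\to0$.

\subsection{Subshifts of finite type}
Let $(\Sigma,\sigma,\mu)$ be a two-sided mixing subshift of finite type with the Gibbs measure of a H\"older potential. Let $\Sigma_+$ be the one-sided shift formed by the coordinates $x_i$, $i\ge0$. For a symbol $a$ put $[a]=\{x:x_0=a\}$. We use two standard facts \cite{Bo,Cl}.

\begin{lemma}\label{sft}
\begin{enumerate}
\item The restriction of $\mu$ to $[a]$ is equivalent to the product of its marginals on $(x_i)_{i<0}$ and on $(x_i)_{i>0}$.
\item For every H\"older $\varphi$ there is a H\"older $g$ such that $\varphi+g\circ\sigma-g$ depends only on $(x_i)_{i\ge0}$. The same holds with $(x_i)_{i\le0}$ in place of $(x_i)_{i\ge0}$.
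\end{enumerate}
\end{lemma}

We set $S_n\varphi=\sum_{i=0}^{n-1}\varphi\circ\sigma^i$ and $S_{-n}\varphi=-\sum_{i=1}^{n}\varphi\circ\sigma^{-i}$ for $n\ge0$. A cocycle $\varphi$ is \emph{aperiodic} if the equation $e^{it\varphi}=c\cdot(g\circ\sigma)/g$ has no solution with $t\neq0$, $|c|=1$ and $g$ a measurable function of modulus one. The same definition is used over an Anosov diffeomorphism.

\subsection{Horocycle flows and the skew product}
Put $U=\{u_t:t\in\R\}$ and, for $r\in\R$ and $n>0$,
$$v_r=\begin{pmatrix}1&0\\r&1\end{pmatrix},\qquad D_n=\begin{pmatrix}n^{-1/2}&0\\0&n^{1/2}\end{pmatrix},\qquad\text{so that}\quad D_n^{-1}u_tD_n=u_{nt},\quad D_n^{-1}v_rD_n=v_{r/n}.$$
The horocycle flow $y\mapsto yu_t$ on $Y$ is mixing, has zero entropy and has no periodic orbits. We write $y\sim\bar y$ if $\bar y\in yU$. This is a Borel equivalence relation, and the unique $t$ with $\bar y=yu_t$ is a Borel function of the pair.

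Let $B_\epsilon$ be the set of matrices in $SL_2(\R)$ whose entries differ from those of the identity by less than $\epsilon$. We also regard it as a subset of $G$. The conditions $\bar y\in yB_\epsilon$ define the uniform structure of the compact space $Y$. Since $\Gamma$ is cocompact and torsion-free, there is $\delta_\Gamma>0$ such that
\begin{equation}\label{trace}
|\operatorname{tr}\gamma|\ge2+\delta_\Gamma\qquad\text{for all }\gamma\in\Gamma\setminus\{e\}.
\end{equation}

\begin{lemma}\label{cover}
There are at most countably many coverings $Y\to Y'$. If $\pi_1\ne\pi_2$ are two of them, then $\pi_1(y)\sim\pi_2(y)$ only on a null set.
\end{lemma}
\begin{proof}
A covering has the form $\Gamma g\mapsto\Gamma'hg$ with $h\Gamma h^{-1}\subset\Gamma'$. As $\Gamma$ has trivial centralizer, $h$ is determined by the homomorphism $\Gamma\to\Gamma'$ it induces. There are countably many homomorphisms because $\Gamma$ is finitely generated.

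If $\Gamma'h_1g=\Gamma'h_2gu_t$, then $gu_tg^{-1}=h_2^{-1}\gamma'h_1$ for some $\gamma'\in\Gamma'$, so this element fixes $g\cdot\infty\in\partial\mathbb H$. When $\pi_1\neq\pi_2$, the countably many elements $h_2^{-1}\gamma'h_1$ are nontrivial, and each has at most two fixed points in $\partial\mathbb H$. This confines $g$ to a null set.
\end{proof}

Let $W=Y\times M$ and $\PP=\mu\times m\times\nu$. We let $\R^2$ act on $W$ by
$$w[r,t]=(yu_{r+t},K_t(z)),\qquad w=(y,z).$$
In this notation $T^n(x,w)=(\sigma^nx,w[n,S_n\varphi(x)])$ for all $n\in\Z$, and $w[s,0]=(yu_s,z)$. The map
\begin{equation}\label{conj}
H_g(x,w)=(x,w[0,g(x)])
\end{equation}
conjugates $T$ to the skew product with cocycle $\varphi+g\circ\sigma-g$. Composing a factor map with $H_g$ does not affect the form asserted in Theorem \ref{main}: the function $\tau$ is replaced by $\tau\circ H_g+g$. By Lemma \ref{sft} we may therefore make the following assumption.

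\begin{as}\label{onesided}
The cocycle $\varphi$ depends only on $(x_i)_{i\ge0}$.
\end{as}

\section{Statistical properties of $\varphi$}
We first state the limit theorems that we need.

\begin{lemma}\label{stat}
Let $\varphi$ be H\"older, aperiodic and of zero mean, and let Assumption \ref{onesided} hold.
\begin{enumerate}
\item $S_n\varphi/\sqrt n$ converges in law to $\mathcal N(0,\rho^2)$ with $\rho>0$, and $\sup_{n\ne0}|S_n\varphi(x)|/|n|^{2/3}<\infty$ for a.e. $x$.
\item If $t_n/\sqrt n\to t$, then $\sqrt n\,\mu\{t_n-1\le S_n\varphi\le t_n\}\to\mathfrak n(t)$, where $\mathfrak n$ is the density of $\mathcal N(0,\rho^2)$.
\item The map $\sigma_\varphi(x,t)=(\sigma x,t+\varphi(x))$ on $\Sigma_+\times\R$ is exact and conservative.
\item The map $(x,t,y)\mapsto(\sigma x,t+\varphi(x),yu_1)$ on $\Sigma\times\R\times Y$ is ergodic.
\end{enumerate}
\end{lemma}

Part 1 follows from the central limit theorem and the law of the iterated logarithm for $\sigma$ and $\sigma^{-1}$ \cite{GH,DP}. It is unchanged by adding a bounded coboundary, so it does not need Assumption \ref{onesided}. Part 2 is the local limit theorem \cite{GH,AD01}. In part 3, exactness is proved in \cite{Gu,AD02} and conservativity follows from \cite{At}. Consequently the natural extension of $\sigma_\varphi$, which acts on $\Sigma\times\R$, is conservative and ergodic \cite[Section 3.1]{Aa}. The product of such a map with a mixing automorphism of a probability space is ergodic \cite{FW}, which gives part 4.

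The next lemma will let us make two trajectories meet. Choose independently $x$ according to $\mu$, an integer $n$ uniformly in $\{1,\dots,N\}$ and $\theta$ uniformly in $[0,1]^2$. Let $\Lambda_N$ be the law of $(n,S_n\varphi(x))+\theta$ on $\R^2$.

\begin{lemma}\label{spread}
There are $\kappa>0$ and $N_0$ such that for all $N\ge N_0$, $|s|\le\kappa N$ and Borel $A\subset\R^2$
$$|\Lambda_N(A+(s,0))-\Lambda_N(A)|\le\tfrac12.$$
\end{lemma}
\begin{proof}
The image of $\Lambda_N$ under $(r,t)\mapsto(r/N,t/\sqrt N)$ has density
$$p_N(r,t)=\sqrt N\,\mu\{t\sqrt N-1\le S_{\lfloor Nr\rfloor}\varphi\le t\sqrt N\}\quad\text{for }1\le Nr<N+1,$$
and zero otherwise. By part 2 of Lemma \ref{stat}, $p_N$ converges a.e. to the probability density $p(r,t)=r^{-1/2}\mathfrak n(t/\sqrt r)\mathbf 1_{(0,1)}(r)$. By Scheff\'e's lemma it converges in $L^1(\R^2)$. The claim follows from the continuity of translations of $p$ in $L^1$.
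\end{proof}

We can now prove the first assertion of Theorem \ref{mainsft}. Arguments of this kind are classical for skew products, see \cite{Kat,Gu}.

\begin{lemma}\label{kolm}
$T$ is Kolmogorov and $h(T)=h_\mu(\sigma)$.
\end{lemma}
\begin{proof}
$T$ is the natural extension of the endomorphism $T_+$ of $\Sigma_+\times W$ given by the same formula. Suppose that $f$ is bounded and $f=f_n\circ T_+^n$ for every $n$. Then for a.e. $w$
$$f(x,w[0,t])=f_n(\sigma^nx,w[n,t+S_n\varphi(x)])$$
is, for every $n$, a function of $\sigma_\varphi^n(x,t)$. By exactness it is a.e. constant in $(x,t)$. So $f$ is a function of $w$ which is invariant under the flow $w\mapsto w[0,t]$. This flow is the product of a mixing and an ergodic flow, hence it is ergodic and $f$ is constant. Thus $T_+$ is exact.

By the Abramov--Rokhlin formula it remains to show that the fiber entropy vanishes, and it is enough to consider $M$ and $Y$ separately. Let $\mathcal Q$ be a finite partition of $M$. Given $\epsilon>0$, choose $\delta>0$ with $H(K_s\mathcal Q\mid\mathcal Q)<\epsilon$ for $|s|\le\delta$. With $R_n=\max_{i\le n}|S_i\varphi(x)|$ we have
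$$H\Big(\bigvee_{i=0}^{n-1}K_{-S_i\varphi(x)}\mathcal Q\Big)\le\epsilon n+H\Big(\bigvee_{|j|\le R_n/\delta+1}K_{j\delta}\mathcal Q\Big).$$
The last term is $o(n)$ for a.e. $x$, because $R_n=o(n)$. For a partition of $Y$ the same estimate holds with $R_n=O(n)$, and the last term is $o(n)$ because the horocycle flow has zero entropy. Bounded convergence finishes the proof.
\end{proof}

\section{Fiber dynamics}
In this section the base plays no role.

\subsection{Horocycles which stay close}
For $I\subset\Z$, we say that a family of real numbers $(\alpha_i)_{i\in I}$ is \emph{$C$-steady} if
$$|\alpha_j-\alpha_i-(j-i)|\le C|j-i|^{2/3}\qquad\text{for all }i,j\in I.$$
We will repeatedly use the identity
\begin{equation}\label{matrix}
u_{-A}\begin{pmatrix}a&b\\c&d\end{pmatrix}u_B=\begin{pmatrix}a-Ac&b+aB-dA-cAB\\c&d+cB\end{pmatrix}.
\end{equation}

\begin{lemma}\label{close}
For every $C\ge1$ there are $\epsilon(C)>0$ and $C_1>0$, depending only on $C$ and $\Gamma$, with the following property. Let $p,q\in Y$, let $(\alpha_i)_{i\in I}$ and $(\beta_i)_{i\in I}$ be $C$-steady, and suppose that
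$$qu_{\beta_i}=pu_{\alpha_i}g_i,\qquad g_i=\begin{pmatrix}a_i&b_i\\c_i&d_i\end{pmatrix}\in B_{\epsilon(C)},\qquad\text{for all }i\in I.$$
\begin{enumerate}
\item If $I$ lies in an interval of length $n\ge32$ and $\#I\ge n/2$, then for some $i\in I$
$$|c_i|\le C_1n^{-4/3},\qquad|a_i-1|+|d_i-1|\le C_1n^{-1/3}.$$
\item If $I$ is a subset of $\N$ or of $-\N$ with lower density greater than $1/2$, then $p\sim q$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first choose a small $\eta\le1/C$, and then $\epsilon=\epsilon(C)\le\eta/2$. For $i,j\in I$ write $\ell=j-i$, $A=\alpha_j-\alpha_i$ and $B=\beta_j-\beta_i$. Note that $|A|,|B|\le2C|\ell|$.

\medskip\noindent CLAIM. If $\eta$ is small enough and $\max(|c_i|,|c_j|)\,|\ell|\le\eta$, then
\begin{equation}\label{samelift}
g_j=u_{-A}g_iu_B\qquad\text{and}\qquad|(a_i-d_i)\ell-c_i\ell^2|\le C_2|\ell|^{2/3},
\end{equation}
where $C_2$ depends only on $C$.

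\medskip
Let $h=u_{-A}g_iu_B$. Both $pu_{\alpha_j}h$ and $pu_{\alpha_j}g_j$ equal $qu_{\beta_j}$, so $hg_j^{-1}$ is conjugate to an element of $\Gamma$. By \eqref{matrix},
$$\operatorname{tr}(hg_j^{-1})=(a_i-Ac_i)d_j-(b_i+a_iB-d_iA-c_iAB)c_j-c_ib_j+(d_i+c_iB)a_j=2+O(\epsilon+C\eta),$$
with an absolute implied constant. For small $\eta$ this trace is positive and less than $2+\delta_\Gamma$. By \eqref{trace} the matrices $h$ and $g_j$ are equal. Their upper right entries give $|a_iB-d_iA-c_iAB|\le2\epsilon$. Now $A$ and $B$ differ from $\ell$ by at most $C|\ell|^{2/3}$, and so $|c_i|\,|AB-\ell^2|\le3C^2\eta|\ell|^{2/3}$. This gives the inequality in \eqref{samelift} for $\ell\ne0$, and for $\ell=0$ it is trivial. The claim is proved.

We also need a simple count. For $c\ne0$, $e\in\R$ and $Q>0$,
\begin{equation}\label{count}
\#\{\ell\in\Z:|e\ell-c\ell^2|\le Q\}\le4\sqrt{Q/|c|}+2,
\end{equation}
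because every such $\ell$ is within $\sqrt{Q/|c|}$ of one of the two roots of the polynomial.

We prove part 1. For $k\ge1$ put $L_k=2^{-k}n$ and
$$I_k=\{i\in I:\eta/(2L_k)<|c_i|\le\eta/L_k\},\qquad I_0=\{i\in I:|c_i|\le\eta/n\}.$$
These sets partition $I$. If $k\ge1$ and $I_k\ne\emptyset$, then $L_k>\eta/(2\epsilon)\ge1$. Let $J$ be an interval of length $L_k$ and fix $i\in I_k\cap J$. The claim applies to $i$ and every $j\in I_k\cap J$, so by \eqref{count}
$$\#(I_k\cap J)\le4\sqrt{2C_2L_k^{5/3}/\eta}+2\le C_3L_k^{5/6},$$
where $C_3$ does not depend on $\epsilon$. Covering $I$ by $2^k$ such intervals, we get $\#I_k\le C_3nL_k^{-1/6}$. Hence
$$\sum_{k\ge1}\#I_k\le C_3n\,\frac{(2\epsilon/\eta)^{1/6}}{1-2^{-1/6}}\le\frac n4,$$
if $\epsilon$ is small enough. This fixes $\epsilon$, and shows that $\#I_0\ge n/4$.

Fix $i\in I_0$. The claim applies to $i$ and every $j\in I_0$, so
$$|(a_i-d_i)\ell-c_i\ell^2|\le C_2n^{2/3}$$
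for at least $n/4$ integers $\ell\in[-n,n]$. By \eqref{count}, $|c_i|=O(n^{-4/3})$. One of these integers has $|\ell|\ge n/16$, and it gives $|a_i-d_i|=O(n^{-1/3})$. Finally $(a_i+d_i)^2=4+4b_ic_i+(a_i-d_i)^2$, so $a_i+d_i=2+O(n^{-2/3})$. Part 1 follows.

For part 2, apply part 1 to $I\cap[-n,n]$, which lies in an interval of length $n$, for all large $n=2^k$. Denote the resulting index by $i(k)$. For large $k$ we have
$$\max(|c_{i(k)}|,|c_{i(k+1)}|)\,|i(k+1)-i(k)|\le2C_1n^{-1/3}\le\eta.$$
By \eqref{samelift} and \eqref{matrix}, the sequence $c_{i(k)}$ is eventually constant. It tends to $0$, so it is eventually $0$. Then \eqref{matrix} shows that $a_{i(k)}$ is eventually constant too, hence eventually $1$. So $g_{i(k)}\in U$ for large $k$, and $p\sim q$.
\end{proof}

\subsection{Clocks}
\begin{df}
Let $R$ be an automorphism of a probability space $(\Omega,P)$. A Borel map $\psi:\Omega\to Y$ is \emph{$C$-steady on a set $E$} if, whenever $\omega\in E$ and $R^n\omega\in E$,
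$$\psi(R^n\omega)=\psi(\omega)u_t\quad\text{for some $t$ with }|t-n|\le C|n|^{2/3}.$$
It is a \emph{clock} for $R$ if $\psi\circ R\sim\psi$ a.e. and there are sets of measure arbitrarily close to $1$ on each of which $\psi$ is $C$-steady for some $C$.
\end{df}

\begin{lemma}\label{clocks}
Let $R$ be ergodic.
\begin{enumerate}
\item Suppose that two clocks $\psi_1,\psi_2$ are $C$-steady on a set $E$ with $P(E)>1/2$, and that $\psi_2\in\psi_1B_{\epsilon(C)}$ on $E$. Then $\psi_1\sim\psi_2$ a.e.
\item If $\psi$ is a clock and $V_t$ is a flow commuting with $R$, then $\psi\circ V_t\sim\psi$ a.e. for every $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a.e. $\omega$, the set $I=\{i\ge0:R^i\omega\in E\}$ has density $P(E)$. Write $\psi_1(R^i\omega)=\psi_1(\omega)u_{\alpha_i}$ and $\psi_2(R^i\omega)=\psi_2(\omega)u_{\beta_i}$. Since there are no periodic horocycles, both families are $C$-steady on $I$. Part 1 now follows from Lemma \ref{close}.

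For part 2, let $\psi$ be $C$-steady on $E$, with $P(E)>0.9$. The clock $\psi\circ V_t$ is $C$-steady on $V_{-t}E$. For small $t$ it lies in $\psi B_{\epsilon(C)}$ on a set of measure greater than $0.9$. By part 1, $\psi\circ V_t\sim\psi$ a.e. for small $t$. The numbers $t$ with this property form a subgroup of $\R$, so all $t$ have it.
\end{proof}

\subsection{Renormalization}
\begin{prop}\label{renorm}
Let $f:Y\to Y'$ be Borel. Suppose that there are Borel sets $E_1\subset E_2\subset\cdots$ with $m(E_k)\to1$, and constants $C_k\ge1$, such that
\begin{equation}\label{dev}
y,\ yu_s\in E_k\quad\Longrightarrow\quad f(yu_s)=f(y)u_{s'}\ \text{ with }\ |s'-s|\le C_k(1+|s|^{2/3}).
\end{equation}
Then there is a covering $\pi:Y\to Y'$ such that $f\sim\pi$ a.e.
\end{prop}
\begin{proof}
Fix a Riemannian distance $d$ on $Y'$. The function $\epsilon(\cdot)$ below refers to the lattice $\Gamma'$. For $n\in\N$ put $f_n(y)=f(yD_n)D_n^{-1}$. If $y,yu_t\in E_kD_n^{-1}$, then \eqref{dev} with $s=nt$ gives
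\begin{equation}\label{devn}
f_n(yu_t)=f_n(y)u_{t'}\quad\text{with}\quad|t'-t|\le C_kn^{-1/3}(1+|t|^{2/3}).
\end{equation}
Let
$$\mathcal H=\{g\in G:\ d(f_n(yg),f_n(y)g)\to0\text{ in measure as }n\to\infty\}.$$
Right translations preserve $m$ and are uniformly continuous on $Y'$, so $\mathcal H$ is a subgroup. By \eqref{devn} it contains $U$.

Fix $k$ with $m(E_k)>0.9$ and put $C=C_k$. By Lusin's theorem there is a compact $E\subset E_k$ with $m(E)>0.9$ on which $f$ is continuous.

\medskip\noindent\emph{Step 1: $v_\delta\in\mathcal H$ for all small $\delta>0$.}
Let $0<\delta\le1/20$, $r=\delta/n$ and $\chi(t)=t/(1+rt)$. Multiplying matrices, we find
\begin{equation}\label{shear}
v_ru_t=u_{\chi(t)}\mathbf b(t),\qquad\mathbf b(t)=\begin{pmatrix}(1+rt)^{-1}&0\\r&1+rt\end{pmatrix}.
\end{equation}
For $|t|\le2n$ we have $\mathbf b(t)\in B_{3\delta}$, and for $0\le t\le n$ we have $1/2\le\chi'(t)\le1$. Define
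$$I=I(y,n)=\{0\le i\le n:\ yv_ru_i\in E\ \text{ and }\ yu_{\chi(i)}\in E\}.$$
Since the horocycle flow is mixing and $|\chi(j)-\chi(i)|\ge|j-i|/2$, for every fixed $\vartheta\in(0,1]$ the proportion of $0\le i\le\vartheta n$ with $yu_{\chi(i)}\in E$ tends to $m(E)$ in $L^2(m)$. The same holds for the condition $yv_ru_i\in E$. Therefore $\#I\ge n/2$ with probability tending to $1$, and $i_0=\min I$ satisfies $i_0/n\to0$ in probability.

Suppose that $y,yv_r\in E_{k'}$ for some $k'\ge k$. By \eqref{dev}, for $i\in I$ we can write
$$f(yv_ru_i)=f(yv_r)u_{\beta_i},\qquad f(yu_{\chi(i)})=f(y)u_{\chi(i)+e_i},$$
and both $|\beta_{i_0}-i_0|$ and $|e_{i_0}|$ are at most $C_{k'}(1+i_0^{2/3})$. We may take $k'$ as large as we wish, and $i_0/n\to0$ in probability. So with probability tending to $1$ the numbers $\beta_i,e_i$ are defined, and $|\beta_{i_0}-i_0|$ and $|e_{i_0}|$ are at most $Cn^{2/3}$. From now on we restrict to this event and to $\#I\ge n/2$. Applying \eqref{dev} to pairs of points of $E$, we obtain for $i,j\in I$
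$$|\beta_j-\beta_i-(j-i)|\le2C|j-i|^{2/3},\qquad|e_j-e_i|\le2C|j-i|^{2/3}.$$
In particular $|\beta_i-i|\le3Cn^{2/3}$ and $|e_i|\le3Cn^{2/3}$ for all $i\in I$.

Put $\alpha_i=\chi^{-1}(\chi(i)+e_i)$, where $\chi^{-1}(t)=t/(1-rt)$. Then
$$\alpha_i-i=\Theta(\chi(i),e_i),\qquad\Theta(t,e)=\chi^{-1}(t+e)-\chi^{-1}(t).$$
On $[-2n,2n]$ we have $|(\chi^{-1})'|\le2$ and $|(\chi^{-1})''|\le3r$. Hence for large $n$, $0\le t\le n$ and $|e|\le3Cn^{2/3}$,
$$|\Theta|\le2|e|,\qquad|\partial_e\Theta|\le2,\qquad|\partial_t\Theta|\le9\delta Cn^{-1/3}.$$
It follows that $|\alpha_i-i|\le6Cn^{2/3}$ and
$$|\alpha_j-\alpha_i-(j-i)|\le4C|j-i|^{2/3}+9\delta Cn^{-1/3}|j-i|\le5C|j-i|^{2/3}.$$
So both $(\alpha_i)$ and $(\beta_i)$ are $5C$-steady.

Let $p=f(y)v_r$ and $q=f(yv_r)$. By \eqref{shear}, for $i\in I$,
$$pu_{\alpha_i}=f(yu_{\chi(i)})\,\mathbf b(\alpha_i),\qquad qu_{\beta_i}=f\big(yu_{\chi(i)}\mathbf b(i)\big).$$
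Both arguments of $f$ lie in $E$, where $f$ is uniformly continuous. So if $\delta$ is small enough, independently of $n$ and $y$, then $qu_{\beta_i}=pu_{\alpha_i}g_i$ with $g_i\in B_{\epsilon(5C)}$.

Take the index $i$ given by part 1 of Lemma \ref{close}. Then $q=pg$ with $g=u_{\alpha_i}g_iu_{-\beta_i}$. We have $\alpha_i,\beta_i=O(n)$ and $\alpha_i-\beta_i=O(n^{2/3})$, so \eqref{matrix} yields
$$g=\begin{pmatrix}1+O(n^{-1/3})&O(n^{2/3})\\O(n^{-4/3})&1+O(n^{-1/3})\end{pmatrix}.$$
Thus $D_ngD_n^{-1}$ is within $O(n^{-1/3})$ of the identity. For $\bar y=yD_n^{-1}$ we get
$$f_n(\bar yv_\delta)=f(yv_r)D_n^{-1}=f(y)v_rgD_n^{-1}=f_n(\bar y)\,v_\delta\,(D_ngD_n^{-1}).$$
This holds on a set of $\bar y$ whose measure tends to $1$. So $v_\delta\in\mathcal H$.

\medskip\noindent\emph{Step 2: a subsequence of $f_n$ converges in measure to a covering.}
The subgroups $U$ and $\{v_r\}$ generate $G$, so Step 1 gives $\mathcal H=G$. Let $\omega$ be a probability measure on $G$ with positive continuous density. By bounded convergence and Fubini's theorem there are points $y_n\in Y$ such that
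$$\int_Gd(f_n(y_ng),f_n(y_n)g)\,d\omega(g)\to0.$$
By compactness, along a subsequence we have $y_n=y_*h_n$ with $h_n\to e$, and $f_n(y_n)\to y_*'$. Left translations preserve Haar measure, so along this subsequence
$$f_n(y_*g)=f_n(y_nh_n^{-1}g)\longrightarrow y'_*g$$
in measure on every compact set of $g\in G$. The left side does not change when $g$ is multiplied on the left by an element of the stabilizer of $y_*$. Hence that stabilizer also fixes $y'_*$. So $\pi(y_*g)=y'_*g$ defines a covering, and $f_n\to\pi$ in measure along the subsequence.

\medskip\noindent\emph{Step 3: conclusion.}
By \eqref{devn}, each $f_n$ is a clock for the ergodic map $y\mapsto yu_1$, and it is $2C$-steady on $ED_n^{-1}$. The covering $\pi$ is a clock which is steady everywhere. For a large $n$ from the subsequence, $f_n\in\pi B_{\epsilon(2C)}$ on a set of measure greater than $0.9$. By Lemma \ref{clocks}, $f_n\sim\pi$ a.e. Since $D_n$ normalizes $U$ and $\pi$ commutes with $D_n$, this means that $f\sim\pi$ a.e.
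\end{proof}

\section{Establishing rigidity}
We return to the skew product $T$, which is ergodic by Lemma \ref{kolm}. In Sections 5.1 and 5.2 we fix a Borel map $\psi:\Sigma\times W\to Y'$ such that for a.e. $p$ and all $n\in\Z$
\begin{equation}\label{clockT}
\psi(T^np)=\psi(p)u_{n+\Delta_n(p)},\qquad\sup_{n\ne0}\frac{|\Delta_n(p)|}{|n|^{2/3}}<\infty.
\end{equation}
It is a clock for $T$, being $C$-steady on the set where the supremum is at most $C$. We will show that $\psi(x,y,z)\sim\pi(y)$ a.e. for some covering $\pi$.

\subsection{Removing the base coordinate}
\begin{lemma}\label{hopf}
There is a Borel map $\psi_0:W\to Y'$ such that $\psi(x,w)\sim\psi_0(w)$ a.e. Moreover, for every $v\in\R^2$ we have $\psi_0(w[v])\sim\psi_0(w)$ for a.e. $w$.
\end{lemma}
\begin{proof}
The action of $\R^2$ on $W$ commutes with $T$. By Lemma \ref{clocks}, for every $v\in\R^2$ we have $\psi(x,w[v])\sim\psi(x,w)$ a.e. For a fixed $x$, the vectors $v$ for which this holds for a.e. $w$ form a subgroup of $\R^2$. For a.e. $x$ this subgroup has full measure, so it is all of $\R^2$. Consequently, for every Borel map $v:\Sigma\to\R^2$,
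\begin{equation}\label{slide}
\psi(x,w[v(x)])\sim\psi(x,w)\quad\text{a.e.}
\end{equation}

\emph{Stable pairs.} Choose $p=(x,w)$ according to $\PP$, and choose $\bar x$ according to the conditional measure of $\mu$ given $(x_i)_{i\ge0}$. Then $\bar p=(\bar x,w)$ also has law $\PP$. We claim that $\psi(p)\sim\psi(\bar p)$ almost surely.

Let $\psi$ be $C$-steady on $E$, with $\PP(E)>0.9$. The map $\psi$ is a limit in measure of maps depending only on $w$ and finitely many coordinates of $x$. So there are $k\in\N$ and a set $E^*$ with $\PP(E^*)>0.9$ with the following property. If $p_1,p_2\in E^*$ have the same $W$ coordinate, and their $\Sigma$ coordinates agree at all places $|i|\le k$, then $\psi(p_2)\in\psi(p_1)B_{\epsilon(C)}$.

By the ergodic theorem, applied separately to $p$ and to $\bar p$, the set
$$I=\{n\ge k:\ T^np\in E\cap E^*\ \text{ and }\ T^n\bar p\in E\cap E^*\}$$
almost surely has lower density at least $0.6$. By Assumption \ref{onesided}, for $n\ge0$ the points $T^np$ and $T^n\bar p$ have the same $W$ coordinate. Their $\Sigma$ coordinates agree at all places $i\ge-n$. Hence $\psi(T^n\bar p)\in\psi(T^np)B_{\epsilon(C)}$ for $n\in I$. The families $n+\Delta_n(p)$ and $n+\Delta_n(\bar p)$ are $C$-steady on $I$, so part 2 of Lemma \ref{close} proves the claim.

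\emph{Unstable pairs.} Choose $g$ so that $\varphi^-=\varphi+g\circ\sigma-g$ depends only on $(x_i)_{i\le0}$. With $H_g$ as in \eqref{conj}, the map $\psi^-=\psi\circ H_g^{-1}$ satisfies \eqref{clockT} for the skew product with cocycle $\varphi^-$. By \eqref{slide}, $\psi^-\sim\psi$ a.e. We repeat the previous argument for $\psi^-$, using the times $n\le-k$. It shows that $\psi(x,w)\sim\psi(\bar x,w)$ almost surely also when $\bar x$ is chosen according to the conditional measure given $(x_i)_{i\le0}$.

By part 1 of Lemma \ref{sft}, we can pass from a typical $x\in[a]$ to a typical $\bar x\in[a]$ by first replacing the negative coordinates and then the positive ones. Hence $\psi(x,w)\sim\psi(\bar x,w)$ for a.e. $(x,\bar x,w)\in[a]\times[a]\times W$. Fixing a typical $\bar x$, we obtain a Borel map $\psi_a:W\to Y'$ with $\psi(x,w)\sim\psi_a(w)$ a.e. on $[a]\times W$.

Finally, by \eqref{clockT} and \eqref{slide},
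$$\psi(x,w)\sim\psi(\sigma x,w[1,\varphi(x)])\sim\psi(\sigma x,w)\quad\text{a.e.}$$
So $\psi_a\sim\psi_b$ a.e. whenever the transition $ab$ is allowed. The subshift is irreducible, so any $\psi_a$ can serve as $\psi_0$. The last assertion follows from \eqref{slide}.
\end{proof}

\subsection{Good points}
We now transfer the estimate \eqref{clockT} from the trajectories of $T$ to the direction in $W$ along which $z$ is constant.

\begin{lemma}\label{good}
There are Borel sets $E_1\subset E_2\subset\cdots\subset W$ with $(m\times\nu)(E_k)\to1$, and constants $C_k$, such that
$$w,\ w[s,0]\in E_k\quad\Longrightarrow\quad\psi_0(w[s,0])=\psi_0(w)u_{s'}\ \text{ with }\ |s'-s|\le C_k(1+|s|^{2/3}).$$
\end{lemma}
\begin{proof}
By Lemma \ref{hopf}, for a.e. $p=(x,w)$ we can write $\psi(p)=\psi_0(w)u_{\tau_0(p)}$, and $\psi_0(w[\theta])\sim\psi(p)$ for a.e. $\theta\in[0,1]^2$. Let $A$ be the set of $p=(x,w)$ such that
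$$\psi_0(w[\theta])=\psi(p)u_t\quad\text{with }|t|\le C_0$$
for a set of $\theta\in[0,1]^2$ of measure at least $0.99$. We fix $C_0$ so large that $\PP(A)>0.99$. Let $A_k$ be the set of $p$ which satisfy \eqref{clockT} and the following conditions:
\begin{enumerate}
\item $\tau_0(p)$ is defined and $|\tau_0(p)|\le k$;
\item $|\Delta_n(p)|\le kn^{2/3}$ for all $n\ge1$;
\item $\#\{1\le n\le N:T^np\in A\}\ge0.98N$ for all $N\ge k$.
\end{enumerate}
These sets increase, and $\PP(A_k)\to1$ by the ergodic theorem. Therefore the sets
$$E_k=\{w\in W:\ \mu\{x:(x,w)\in A_k\}\ge0.99\}$$
also increase, and their measures tend to $1$.

For $w\in E_k$ and $N\ge k$, let $\mathcal G(w,N)$ be the set of $(r,t)\in\R^2$ such that
$$\psi_0(w[r,t])=\psi_0(w)u_{r'}\quad\text{with }|r'-r|\le(2k+C_0+1)N^{2/3}.$$
Suppose that $p=(x,w)\in A_k$, that $1\le n\le N$, that $T^np\in A$, and that $\theta$ is as in the definition of $A$ for the point $T^np$. For $(r,t)=(n,S_n\varphi(x))+\theta$ we then have
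$$\psi_0(w[r,t])=\psi(T^np)u_{t'}=\psi_0(w)u_{\tau_0(p)+n+\Delta_n(p)+t'},\qquad|t'|\le C_0,$$
so $(r,t)\in\mathcal G(w,N)$. It follows that
$$\Lambda_N(\mathcal G(w,N))\ge0.99\cdot0.98\cdot0.99>0.95.$$

Now let $w$ and $\bar w=w[s,0]$ belong to $E_k$. Take $N=\lceil\max(k,N_0,|s|/\kappa)\rceil$, with $N_0$ and $\kappa$ from Lemma \ref{spread}. That lemma gives $\Lambda_N(\mathcal G(\bar w,N)+(s,0))>0.45$. So there is $(r,t)\in\mathcal G(w,N)$ with $(r-s,t)\in\mathcal G(\bar w,N)$. Since $w[r,t]=\bar w[r-s,t]$, we obtain $\psi_0(\bar w)=\psi_0(w)u_{s'}$ with
$$|s'-s|\le2(2k+C_0+1)N^{2/3}\le C_k(1+|s|^{2/3})$$
for a suitable $C_k$.
\end{proof}

\begin{prop}\label{allclocks}
If $\psi$ satisfies \eqref{clockT}, then there is a unique covering $\pi:Y\to Y'$ such that $\psi(x,y,z)\sim\pi(y)$ a.e.
\end{prop}
\begin{proof}
For a.e. $z$ the sections $\{y:(y,z)\in E_k\}$ increase to a set of full measure. By Lemma \ref{good}, the map $\psi_0(\cdot,z)$ then satisfies the hypothesis of Proposition \ref{renorm}. So $\psi_0(y,z)\sim\pi_z(y)$ for a.e. $y$, where $\pi_z$ is a covering. By Lemma \ref{cover}, $\pi_z$ is unique and takes countably many values. By Fubini's theorem it is a measurable function of $z$.

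Since $(y,K_t(z))=(y,z)[-t,t]$, Lemma \ref{hopf} shows that $\pi_{K_t(z)}=\pi_z$ a.e. for every $t$. The flow is ergodic, so $\pi_z$ is a.e. equal to a single covering $\pi$.
\end{proof}

\subsection{Construction of $\pi$ and $\Psi$}
\begin{proof}[Proof of Theorem \ref{mainsft}]
The first assertion is Lemma \ref{kolm}. Write the factor map as $\Phi=(\xi,\psi,\zeta)$. For a.e. $p$ and all $n$ we have
$$\psi(T^np)=\psi(p)u_{n+S_n\varphi'(\xi(p))}.$$
Since $\xi$ has law $\mu'$, part 1 of Lemma \ref{stat} shows that $\psi$ satisfies \eqref{clockT}. By Proposition \ref{allclocks},
$$\psi(p)=\pi(y)u_{\tau(p)}$$
for a covering $\pi$ and a measurable function $\tau$. Computing $\psi(Tp)$ in two ways gives
$$\pi(y)u_{1+\varphi(x)+\tau(Tp)}=\pi(y)u_{\tau(p)+1+\varphi'(\xi(p))}.$$
There are no periodic horocycles, so
\begin{equation}\label{cohom}
\varphi'\circ\xi=\varphi+\tau\circ T-\tau.
\end{equation}

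Put $\zeta_0(p)=K'_{-\tau(p)}(\zeta(p))$. From $\zeta(Tp)=K'_{\varphi'(\xi(p))}(\zeta(p))$ and \eqref{cohom} we get
\begin{equation}\label{zeta}
\zeta_0(Tp)=K'_{\varphi(x)}(\zeta_0(p))\quad\text{a.e.}
\end{equation}
For $z\in M$ define $F_z:\Sigma\times\R\times Y\to M'$ by
$$F_z(x,t,y)=K'_{-t}\big(\zeta_0(x,yu_t,K_t(z))\big).$$
Since $T(x,yu_t,K_t(z))=(\sigma x,yu_1u_{t+\varphi(x)},K_{t+\varphi(x)}(z))$, equation \eqref{zeta} shows that for a.e. $z$
$$F_z(\sigma x,t+\varphi(x),yu_1)=F_z(x,t,y)\quad\text{a.e.}$$
By part 4 of Lemma \ref{stat}, $F_z$ is a.e. equal to a constant $\Psi_1(z)$, which depends measurably on $z$. After a measure preserving change of variables this reads
$$\zeta_0(x,y,z)=K'_t\big(\Psi_1(K_{-t}(z))\big)\quad\text{for a.e. }(t,x,y,z).$$
The left side does not depend on $t$, and the right side does not depend on $(x,y)$. So both are a.e. equal to a function $\Psi(z)$. Replacing $(t,z)$ by $(t+s,K_s(z))$ on the right side, we see that $\Psi\circ K_s=K'_s\circ\Psi$ a.e. for every $s$. We have shown that
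$$\zeta(p)=K'_{\tau(p)}(\Psi(z))\quad\text{a.e.}$$

It remains to check that $\Psi$ takes $\nu$ to $\nu'$. Let $A\subset M'$ be Borel. The set of $z'$ for which $\frac1L\int_0^L\mathbf 1_A(K'_t(z'))\,dt\to\nu'(A)$ is invariant under the flow and has full $\nu'$ measure. It contains $\zeta(p)$ for a.e. $p$, because $\zeta$ has law $\nu'$. Hence it contains $\Psi(z)$ for a.e. $z$. By equivariance, the $\nu$-integral of each of these averages at $z'=\Psi(z)$ equals $\nu(\Psi^{-1}A)$. So $\nu(\Psi^{-1}A)=\nu'(A)$.

The covering $\pi$ is unique by Lemma \ref{cover}. It determines $\tau$, and $\tau$ determines $\Psi$. Finally, let $\Phi'$ be a factor map from $T'$ to a third system $T''$, with triple $(\pi',\Psi',\tau')$. The last two coordinates of $\Phi'(\Phi(p))$ are
$$\pi'(\pi(y))u_{\tau''(p)}\quad\text{and}\quad K''_{\tau''(p)}(\Psi'(\Psi(z))),\qquad\text{where }\tau''=\tau+\tau'\circ\Phi.$$
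By uniqueness, the pair assigned to $\Phi'\circ\Phi$ is $(\pi'\circ\pi,\Psi'\circ\Psi)$.
\end{proof}

\subsection{Proofs of the corollaries}
\begin{proof}[Proof of Corollary \ref{corclass}]
By \eqref{cohom}, $(S_n\varphi')\circ\xi-S_n\varphi=\tau\circ T^n-\tau$. Divided by $\sqrt n$, this tends to zero in probability. So the two central limit theorems have the same variance, which proves part 1.

Suppose that the bases and cocycles coincide. For every covering $\pi$ and every factor map of flows $\Psi$, the map $\id\times\pi\times\Psi$ is a factor map from $T$ to $T'$, and Theorem \ref{main} assigns to it the pair $(\pi,\Psi)$. Conversely, every factor map $\Phi$ produces such a pair. Since the assignment respects composition, $\pi$ and $\Psi$ are invertible when $\Phi$ is. An invertible covering exists exactly when the lattices are conjugate in $G$, and the coverings of $Y$ by itself form the group $\mathrm{Isom}^+(\Gamma\backslash\mathbb H)$. This proves parts 2 and 3.
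\end{proof}

For the smooth examples we need analytic aperiodic cocycles.

\begin{lemma}\label{aper}
Let $S$ be a hyperbolic automorphism of $\mathbb T^2$ with Lebesgue measure. If $\varphi$ is H\"older, $\int\varphi=0$ and $\varphi(0)\ne0$, then $\varphi$ is aperiodic.
\end{lemma}
\begin{proof}
Suppose that $e^{it\varphi}=c\cdot(g\circ S)/g$ with $t\ne0$. By Liv\v sic's regularity theorem \cite{PP}, $g$ may be taken continuous. The left side is null-homotopic and $1$ is not an eigenvalue of $S$, so $g$ is null-homotopic too. Write $g=e^{ih}$ with $h$ real and continuous. Then $t\varphi-h\circ S+h$ is continuous with values in a coset of $2\pi\Z$, so it is constant. Its integral is $0$ and its value at $0$ is $t\varphi(0)\ne0$, a contradiction.
\end{proof}

From now on let $S=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ on $\mathbb T^2$ and $\varphi(x_1,x_2)=\cos2\pi x_1$.

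\begin{proof}[Proof of Corollary \ref{coran}]
A generic hyperbolic surface $\Gamma\backslash\mathbb H$ of genus two has exactly two isometries: the identity and the hyperelliptic involution, which preserves orientation. Fix such a surface, and let $J:Y\to Y$ be the covering induced by the involution. On $\mathbb T^2\times Y$ put
$$T_0(x,y)=(S(x),yu_{1+\varphi(x)}),\qquad T_1(x,y)=(S(x),J(y)u_{1+\varphi(x)}).$$
These are real-analytic volume preserving diffeomorphisms, and $T_0^2=T_1^2$. By Theorem \ref{main}, $T_0$ is Kolmogorov. Hence so are $T_0^2$ and $T_1$.

The map $(x,y)\mapsto(x,yD_{1/2})$ conjugates $T_0^2$ to the system \eqref{defT} with base $S^2$, cocycle $\frac12(\varphi+\varphi\circ S)$ and $M$ a point. This cocycle is aperiodic by Lemma \ref{aper}. The conjugacy commutes with $J$ and takes horocycles to horocycles. So Theorem \ref{main} gives a homomorphism
$$\Pi:C(T_0^2)\to\{\id,J\}\cong\Z/2\Z,\qquad\Pi(T_0)=\id,\quad\Pi(T_1)=J.$$
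A square root of $T_1$ would belong to $C(T_0^2)$, but $J$ is not a square in $\Z/2\Z$. This proves part 1. An isomorphism between $T_0$ and $T_1$ would also belong to $C(T_0^2)$, but $\id$ and $J$ are not conjugate. This proves part 2.

For part 3, let $g\mapsto g^*$ be the automorphism of $G$ given by conjugation with $\mathrm{diag}(1,-1)$. It takes $u_t$ to $u_{-t}$. The map $\Gamma g\mapsto\Gamma^*g^*$ conjugates $T_0^{-1}$ to the system \eqref{defT} with base $S^{-1}$, cocycle $\varphi\circ S^{-1}$ and lattice $\Gamma^*$. If $T_0$ or $T_1$ were isomorphic to its inverse, then $T_0^2$ would be isomorphic to $T_0^{-2}$. Rescaling both by $D_{1/2}$ as above and applying Theorem \ref{main}, we would find that $\Gamma$ and $\Gamma^*$ are conjugate in $G$. The surface would then have an orientation reversing isometry, contrary to its choice.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corweak}]
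Kwiatkowski, Lema\'nczyk and Rudolph \cite{KLR} constructed two ergodic $C^\infty$ area preserving diffeomorphisms $R,R'$ of $\mathbb T^2$ which are factors of each other and are not isomorphic. Let $K_t,K'_t$ be their suspension flows with roof $1$. These are ergodic smooth volume preserving flows on closed three-manifolds, and each is a factor of the other.

The flows are not isomorphic. Indeed, if $s$ denotes the height in the suspension, then by ergodicity an isomorphism would pull back the eigenfunction $e^{2\pi is}$ to a constant multiple of $e^{2\pi is}$. After composition with some $K'_t$ it would preserve the height, and it would then induce an isomorphism between $R$ and $R'$.

Form $T$ and $T'$ from these two flows, using the same $S$, $\varphi$ and $\Gamma$. They are smooth volume preserving Kolmogorov diffeomorphisms of closed eight-dimensional manifolds. By part 2 of Corollary \ref{corclass}, each is a factor of the other and they are not isomorphic.
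\end{proof}

\end{document}
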